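\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.05in]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\Cp}{\textup{(C$_p$)}}
\newcommand{\Rp}{\textup{(R$_p$)}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\title[Convergence exponents and Fourier restriction]{Convergence exponents\\ do not determine Fourier restriction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We disprove the general form of the restriction conjecture, according to which the $L^\infty\to L^p$ extension estimate holds whenever the Fourier transform of the surface measure lies in $L^p$. For every $p>2$ that is not an even integer, this fails for some polynomial hypersurface. It also fails for quadratic manifolds with optimal Fourier decay, already in $\R^7$. For an infinite family of the counterexamples we find the complete range of $L^q\to L^p$ extension estimates.
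\end{abstract}

\maketitle

\section{Statement of the main results}

Theorem \ref{thm:main} below identifies the exponents at which a Fourier extension estimate can be verified by testing it on the constant function. Write $e(\theta)=e^{2\pi i\theta}$ and $\square=[-1,1]^d$. For a polynomial map $\phi:\R^d\to\R^l$, let
\[
E^\phi f(x,t)=\int_{\R^d}f(\xi)\,e(x\cdot\xi+t\cdot\phi(\xi))\,d\xi,\qquad (x,t)\in\R^d\times\R^l .
\]
We compare the statements
\begin{gather}
E^\phi\one_\square\in L^p(\R^{d+l}),\tag{C$_p$}\\
\|E^\phi f\|_{L^p(\R^{d+l})}\lesssim\|f\|_\infty\quad\text{for all $f$ supported in $\square$}.\tag{R$_p$}
\end{gather}
Since $|E^\phi f|\le\|f\|_1$, both persist when $p$ increases. The infimum of the $p$ satisfying \Cp{} is the \emph{convergence exponent} $p_c(\phi)$. The infimum of those satisfying \Rp{} is the \emph{extension exponent} $p_e(\phi)$. Clearly $p_c\le p_e$.

\begin{thm}\label{thm:main}
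Let $2<p<\infty$ and suppose that $p$ is not an even integer. Then there are $d\ge1$ and a polynomial $\phi:\R^d\to\R$ such that
\[
p_c(\phi)<p<p_e(\phi).
\]
Moreover, $E^\phi\psi\in L^p$ for every $\psi\in C_c^\infty(\R^d)$.
\end{thm}

The examples are explicit. One of them is the hypersurface in $\R^8$ given by
\begin{equation}\label{eq:example}
\phi(\xi,z)=\big|z-\big(|\xi_1|^2-|\xi_2|^2,\ 2\re\xi_1\bar\xi_2,\ 2\im\xi_1\bar\xi_2\big)\big|^{10},\qquad \xi\in\C^2,\ z\in\R^3 .
\end{equation}
It satisfies $p_c\le 17/5$ and $p_e\ge 7/2$; see Remark \ref{rem:example}.

\subsection{Sharpness of Theorem \ref{thm:main}}\label{sub:even}
The even integers have to be excluded, by an argument of Hardy and Littlewood \cite{HL}. Let $\nu$ be the pushforward of $\one_\square\,d\xi$ to the graph of $\phi$, and let $p=2r$. By Plancherel's theorem, \Cp{} says that the $r$-fold convolution $\nu^{*r}$ lies in $L^2$. Since $|(f\nu)^{*r}|\le\|f\|_\infty^r\nu^{*r}$, this gives \Rp. Thus, for $2<p<\infty$, \emph{the implication \Cp$\Rightarrow$\Rp{} holds for all polynomial hypersurfaces if and only if $p$ is an even integer.}

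\subsection{Comparison to earlier work}
For the sphere and the paraboloid in $\R^n$, the Fourier transform of a smooth positive density lies in $L^p$ exactly when $p>2n/(n-1)$. In these cases the equality $p_e=p_c$ is the $L^\infty$ form of Stein's restriction conjecture (see \cite{Stein}). A proof for the sphere in $\R^3$ was recently announced in \cite{OpenAI}. The same equality is the natural candidate for a restriction conjecture on a general submanifold.

It holds for the moment curve by Drury \cite{Drury85}, and for the quadratic Parsell--Vinogradov manifolds by Mockenhaupt \cite{Mock}. Basu, Guo, Zhang and Zorin-Kranich \cite{BGZZ} used stationary sets to compute $p_c$ for all two-dimensional Parsell--Vinogradov manifolds. They deduced \Rp{} above the first even integer $\ge p_c$, suggested that this rounding is unnecessary for their manifolds, and proposed to compute $p_c$ for general semialgebraic sets. Our starting point was the question of how much such a computation says about restriction. The role of $E^\phi\one$ in higher codimension is also discussed by Cao, Li, Miao and Pang \cite{CLMP}. For positive results on quadratic manifolds, see \cite{Christ,Mock,BLL,GGO}.

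The earlier counterexamples known to us concern other kinds of sets. Bachelis \cite{Bach} showed that the Hardy--Littlewood majorant inequality for Fourier series fails, with any constant, at every $p>2$ that is not even. Green and Ruzsa \cite{GR} and Mockenhaupt and Schlag \cite{MS} showed that it can fail by a power of the degree. Hambrook and \L aba \cite{HaLa} built Cantor measures on which the $L^2$ restriction theorem of Stein--Tomas type is sharp. In these works the set of frequencies is designed to carry arithmetic structure. Theorem \ref{thm:main} is the analogue of Bachelis's theorem for algebraic hypersurfaces, and its mechanism is geometric. We know of no earlier smooth submanifold for which $p_c<p_e$ had been shown.

\subsection{Quadratic manifolds}
The hypersurfaces in Theorem \ref{thm:main} have flat points. In higher codimension, even the best possible curvature does not save the implication. A $d$-dimensional manifold in $\R^n$ cannot have Fourier decay of order greater than $d/2$. If this order is attained, then $p_c=2n/d$, and the constant function and Knapp's example together suggest extension estimates for all $p>2n/d$. This is false.

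\begin{thm}\label{thm:salem}
Let $l\ge3$ and let $d$ be a positive multiple of $2^{l-1}$. There is a quadratic map $Q:\R^d\to\R^l$ such that
\begin{equation}\label{eq:decay}
|E^Q\psi(x,t)|\lesssim_\psi(1+|x|+|t|)^{-d/2}\qquad\text{for all }\psi\in C_c^\infty(\R^d),
\end{equation}
and
\[
p_c(Q)=2+\frac{2l}d<2+\frac{4(l-1)}d\le p_e(Q)\le2+\frac{4l}d .
\]
\end{thm}

The last number is the Stein--Tomas exponent for $L^2$ densities. So when $l$ is large, passing from $L^2$ to $L^\infty$ densities gains only a small fraction of what one would expect.

For the next family we can solve the restriction problem. Let $\K$ be the complex numbers or the quaternions, and let $a=\dim_\R\K\in\{2,4\}$. For $r\ge2$ and $s\ge1$, define
\begin{equation}\label{eq:Q}
Q_{r,s}(\xi)=\xi\xi^*-\frac{|\xi|^2}{r}I,\qquad \xi\in\K^{r\times s}.
\end{equation}
This map takes values in the space $V$ of traceless Hermitian $r\times r$ matrices, which we equip with the inner product $\re\tr(tt')$. Here $d=ars$ and $l=r-1+ar(r-1)/2$.

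\begin{thm}\label{thm:sharp}
Let $r\ge2$ and $Q=Q_{r,1}$.
\begin{enumerate}
\item[(a)] \Cp{} holds if and only if $p>2r-1+\frac1a$, whereas \Rp{} holds if and only if $p\ge2r$.
\item[(b)] Let $\K=\C$ and $1\le p,q\le\infty$. The estimate $\|E^Qf\|_p\lesssim\|f\|_q$ holds for all $f$ supported in $\square$ if and only if
\[
p\ge2r\qquad\text{and}\qquad\frac{r^2+r-1}{rp}+\frac1q\le1 .
\]
\end{enumerate}
\end{thm}

For these manifolds, rounding $p_c$ up to an even integer gives the exact value of $p_e$. The smallest case is a four-dimensional manifold in $\R^7$ with $p_c=7/2$ and $p_e=4$.

\subsection{A few remarks on the proofs and on what remains open}
An oscillatory integral with a quadratic phase is large when its stationary set is large, that is, when the Hessian has low rank. The convergence exponent of $Q$ therefore counts matrices of low rank in the \emph{linear} space formed by the Hessians of $t\cdot Q$. The density $e(\mu|\xi|^2)$ replaces this space by a parallel \emph{affine} space.

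A complex affine variety of positive dimension has points at infinity, so low rank in the affine space would be visible in the linear one. A real variety can instead be compact. For example, the Hermitian matrices of rank one and trace one form a projective space, but no traceless Hermitian matrix has rank one.

A difference of this kind between real and complex zeros also underlies Varchenko's counterexample to semicontinuity of the oscillation index \cite{Var}. Focusing an oscillatory integral on a lower-dimensional variety by a quadratic modulation is the idea of Bourgain's counterexample to H\"ormander's conjecture \cite{Bou}.

Our examples are not generic, and their dimension depends on $p$. They say nothing against Stein's conjecture for hypersurfaces of nonvanishing Gaussian curvature, or against the expectation in \cite{BGZZ} for Parsell--Vinogradov manifolds. We do not determine $p_e$ for the hypersurfaces of Theorem \ref{thm:main}, nor for general $d$ and $l$ in Theorem \ref{thm:salem}.

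Throughout, $\jb{t}=(1+|t|^2)^{1/2}$. Implicit constants may depend on the manifold and on the exponents, but not on $\mu$ or $R$.

\section{Testing quadratic manifolds on Gaussians}\label{sec:gauss}

In this section $2\le p<\infty$ and $Q:\R^d\to\R^l$ is a quadratic map. We write $t\cdot Q(\xi)=\xi\cdot A_t\xi$ with $A_t$ symmetric. For $\mu\in\R$ and $1\le R\le\infty$, set
\[
G_\mu(\xi)=e^{-2\pi|\xi|^2}e(\mu|\xi|^2),\qquad
M_Q(\mu,R)=\int_{|t|\le R}\det\big(I+(A_t+\mu I)^2\big)^{-\frac{p-2}4}\,dt .
\]

\begin{lem}\label{lem:gauss}
There is $c=c(d,p)>0$ such that $\int_{|t|\le R}\int_{\R^d}|E^QG_\mu|^p\,dx\,dt=c\,M_Q(\mu,R)$.
\end{lem}

\begin{proof}[Proof of Lemma \ref{lem:gauss}]
Fix $t$ and diagonalize $A_t+\mu I$. An eigenvalue $b$ contributes the factor
\[
\Big|\int_\R e^{-2\pi(1-ib)\xi^2}e(x\xi)\,d\xi\Big|=(2\jb b)^{-1/2}\exp\Big(-\frac{\pi x^2}{2\jb b^2}\Big).
\]
The integral of its $p$-th power in $x$ is a constant multiple of $\jb b^{1-p/2}$.
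\end{proof}

Two observations let us pass between Gaussians and the cube. First, for any $\phi$ and each fixed $t$, multiplying $f$ by $\psi$ acts on $E^\phi f(\cdot,t)$ as a Fourier multiplier. By Young's inequality and by the M.~Riesz theorem in each variable,
\begin{equation}\label{eq:mult}
\|E^\phi(\psi f)\|_p\le\|\widehat\psi\|_1\|E^\phi f\|_p,\qquad \|E^\phi(\one_\square f)\|_p\lesssim\|E^\phi f\|_p
\end{equation}
for $f\in L^1\cap L^2$. Second, for quadratic $Q$ we have
\begin{equation}\label{eq:galilei}
|E^Q(f(\cdot-v))(x,t)|=|E^Qf(x+2A_tv,t)| .
\end{equation}
Hence translating $f$ does not change $\|E^Qf(\cdot,t)\|_p$ for any $t$.

\begin{lem}\label{lem:tile}
Let $c_0>0$ and $1\le R\le\infty$. Suppose that
\[
\int_{|t|\le R}\int_{\R^d}|E^Qh|^p\,dx\,dt\le B\|h\|_\infty^p
\]
for all $h$ supported in $[-c_0,c_0]^d$. Then $M_Q(\mu,R)\lesssim_{c_0}B$ for all $\mu$.
\end{lem}

\begin{proof}[Proof of Lemma \ref{lem:tile}]
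Tile $\R^d$ by translates of $[-c_0,c_0]^d$. By \eqref{eq:galilei}, the hypothesis applies to the restriction of $G_\mu$ to each tile. The suprema of $|G_\mu|=G_0$ over the tiles are summable, so the triangle inequality and Lemma \ref{lem:gauss} finish the proof.
\end{proof}

\begin{prop}\label{prop:test}
For a quadratic map $Q$, \Cp{} holds if and only if $M_Q(0,\infty)<\infty$. If \Rp{} holds, then $\sup_\mu M_Q(\mu,\infty)<\infty$.
\end{prop}

\begin{proof}[Proof of Proposition \ref{prop:test}]
The second assertion is Lemma \ref{lem:tile} with $R=\infty$.

For the first, choose $\psi\in C_c^\infty$ with $\psi=1/G_0$ on $\square$. Then $\one_\square=\one_\square\psi G_0$, so \eqref{eq:mult} gives $\|E^Q\one_\square\|_p\lesssim\|E^QG_0\|_p$. Conversely, let $\chi$ be smooth and supported in $\square$, with $\sum_{v\in\Z^d}\chi(\cdot-v)=1$. Put $\psi_v=G_0\chi(\cdot-v)$. Then $G_0=\sum_v\psi_v\one_{\square+v}$ and $\sum_v\|\widehat{\psi_v}\|_1<\infty$. By \eqref{eq:mult} and \eqref{eq:galilei}, $\|E^QG_0\|_p\lesssim\|E^Q\one_\square\|_p$. Now apply Lemma \ref{lem:gauss}.
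\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:salem}]
There are symmetric $d\times d$ matrices $A_1,\dots,A_l$ with $A_i^2=I$ and $A_iA_j=-A_jA_i$ for $i\ne j$. To see this, start with one identity matrix of size $d/2^{l-1}$. Then pass from $k$ matrices to $k+1$ matrices of twice the size by taking
\[
\begin{pmatrix}A_i&0\\0&-A_i\end{pmatrix}\quad(1\le i\le k),\qquad\begin{pmatrix}0&I\\I&0\end{pmatrix}.
\]
Let $Q_i(\xi)=\xi\cdot A_i\xi$. Then $A_t^2=|t|^2I$ and $\tr A_t=0$. So $A_t$ has the eigenvalues $\pm|t|$, each with multiplicity $d/2$.

The Fourier transform of $e(\xi\cdot A_t\xi)$ has constant modulus $|2t|^{-d/2}$. Hence $|E^Q\psi|\lesssim|t|^{-d/2}\|\widehat\psi\|_1$. When $|x|$ is much larger than $|t|$, integration by parts gives rapid decay in $x$. This proves \eqref{eq:decay}.

Next,
\[
M_Q(\mu,R)=\int_{|t|\le R}\big(\jb{|t|+\mu}\jb{|t|-\mu}\big)^{-d(p-2)/4}\,dt .
\]
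For $\mu=0$ and $R=\infty$, this is finite exactly when $d(p-2)/2>l$. For $\mu\ge1$, the shell $\mu\le|t|\le\mu+1$ alone gives
\begin{equation}\label{eq:shell}
M_Q(\mu,2\mu)\gtrsim\mu^{\,l-1-d(p-2)/4}.
\end{equation}
Proposition \ref{prop:test} now yields the value of $p_c$ and the lower bound for $p_e$.

The upper bound is the general Stein--Tomas theorem \cite{BS}. It states that if a measure $\nu$ on $\R^n$ satisfies $\nu(B(y,\rho))\lesssim\rho^d$ and $|\widehat\nu(x)|\lesssim|x|^{-d/2}$, with $0<d<n$, then $\|\widehat{f\nu}\|_p\lesssim\|f\|_{L^2(\nu)}$ for $p\ge2+4(n-d)/d$.
\end{proof}

\section{Theorem \ref{thm:main}: Reduction to a quadratic manifold}\label{sec:lift}

We attach to each quadratic manifold a family of hypersurfaces that are flat along it. The order of flatness is a free parameter, which lets us exploit any difference between the growth rates of $M_Q(0,R)$ and $\sup_\mu M_Q(\mu,R)$.

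\begin{prop}\label{prop:lift}
Let $Q:\R^d\to\R^l$ be quadratic, let $m\ge1$ be an integer, and put
\[
\phi(\xi,z)=|z-Q(\xi)|^{2m},\qquad(\xi,z)\in\R^d\times\R^l .
\]
Let $2<p<\infty$, and assume that $\beta:=lp-2m$ satisfies $0<\beta<lp/2-1$.
\begin{enumerate}
\item[(a)] Suppose that $M_Q(0,R)\lesssim R^{\beta'}$ for $R\ge1$ and some $\beta'<\beta$. Then $E^\phi\psi\in L^p$ for all $\psi\in C_c^\infty(\R^{d+l})$, and $\phi$ satisfies \Cp.
\item[(b)] If $\phi$ satisfies \Rp, then $M_Q(\mu,R)\lesssim R^\beta$ for all $\mu\in\R$ and $R\ge1$.
\end{enumerate}
\end{prop}

\begin{proof}[Proof of Proposition \ref{prop:lift}]
Let $(x,t,\lambda)$ be dual to $(\xi,z,\phi)$. If $f(\xi,z)=h(\xi)\chi(z-Q(\xi))$, then the substitution $z=Q(\xi)+w$ gives
\begin{equation}\label{eq:factor}
E^\phi f(x,t,\lambda)=E^Qh(x,t)\,J_\chi(t,\lambda),\qquad J_\chi(t,\lambda)=\int_{\R^l}\chi(w)\,e(t\cdot w+\lambda|w|^{2m})\,dw .
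\end{equation}

(a) Let $\chi\in C_c^\infty(\R^l)$ equal $1$ on a ball centered at the origin. We claim that
\begin{equation}\label{eq:weight}
\int_\R|J_\chi(t,\lambda)|^p\,d\lambda\lesssim\jb t^{-\beta}.
\end{equation}
Put $\eta(w)=\chi(w)-\chi(2w)$. Then $\chi(w)=\sum_{j\ge0}\eta(2^jw)$ for $w\ne0$, and so
\[
J_\chi(t,\lambda)=\sum_{j\ge0}2^{-jl}J_\eta(2^{-j}t,2^{-2mj}\lambda).
\]
On the support of $\eta$, the gradient of $|w|^{2m}$ does not vanish and its Hessian is nondegenerate. Thus $J_\eta$ decays rapidly in $(t,\lambda)$ outside a region $|\lambda|\sim|t|$. In that region it is $O(\jb t^{-l/2})$ by stationary phase \cite[Chapter VIII]{Stein}. Therefore $\|J_\eta(t,\cdot)\|_p\lesssim\jb t^{1/p-l/2}$, and
\[
\|J_\chi(t,\cdot)\|_p\lesssim\sum_{j\ge0}2^{-j\beta/p}\jb{2^{-j}t}^{-(lp/2-1)/p}.
\]
Since $0<\beta<lp/2-1$, the terms decrease geometrically on both sides of $2^j\sim\jb t$. This proves \eqref{eq:weight}.

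Let $F(\xi,z)=G_0(\xi)\chi(z-Q(\xi))$. We use \eqref{eq:factor}, \eqref{eq:weight} and Lemma \ref{lem:gauss}, and decompose dyadically in $|t|$, to get
\[
\|E^\phi F\|_p^p\lesssim\sum_{k\ge0}2^{-k\beta}M_Q(0,2^k)<\infty .
\]
Given $\psi\in C_c^\infty$, choose $\chi$ so that $F>0$ on the support of $\psi$. Then $\psi$ is the product of $F$ and a function in $C_c^\infty$, so $E^\phi\psi\in L^p$ by \eqref{eq:mult}. Taking $\psi=1$ on $\square$ and using \eqref{eq:mult} again gives \Cp.

(b) Choose $0<c_0\le1/100$ so small that $\xi\in[-c_0,c_0]^d$ and $|z-Q(\xi)|\le c_0$ imply $(\xi,z)\in\square$. Let $h$ be supported in $[-c_0,c_0]^d$, and let $\chi$ be the indicator function of the ball $|w|\le c_0/R$. For $|t|\le R$ and $|\lambda|\le R^{2m}$, the phase in $J_\chi$ is at most $1/50$ in absolute value, so $|J_\chi(t,\lambda)|\gtrsim R^{-l}$. By \eqref{eq:factor} and \Rp,
\[
R^{2m-lp}\int_{|t|\le R}\int_{\R^d}|E^Qh|^p\,dx\,dt\lesssim\|E^\phi f\|_p^p\lesssim\|h\|_\infty^p .
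\]
Lemma \ref{lem:tile} gives the conclusion.
\end{proof}

\begin{rem}\label{rem:example}
The quadratic map in \eqref{eq:example} has $d=4$, $l=3$, $A_t^2=|t|^2I$ and $\tr A_t=0$. By the proof of Theorem \ref{thm:salem},
\[
M_Q(0,R)\lesssim1+R^{7-2p}\quad(p\ne7/2),\qquad M_Q(\mu,2\mu)\gtrsim\mu^{4-p}.
\]
Here $m=5$ and $\beta=3p-10$. For $17/5<p<7/2$ we have $0<7-2p<\beta<4-p$ and $\beta<3p/2-1$. So \Cp{} holds and \Rp{} fails throughout this interval.
\end{rem}

\section{Theorem \ref{thm:main}: Counting traceless Hermitian matrices}\label{sec:count}

In this section $Q=Q_{r,s}$ is the map \eqref{eq:Q}. For $t\in V$ we have $t\cdot Q(\xi)=\re\tr(\xi^*t\xi)$, so $A_t$ is left multiplication by $t$ on $\K^{r\times s}$. If $t$ has eigenvalues $\lambda_1,\dots,\lambda_r$, then $A_t$ has the same eigenvalues, each repeated $as$ times.

Weyl's integration formula \cite[Section 4.1]{AGZ} states that Lebesgue measure on Hermitian matrices induces the density $c\prod_{i<j}|\lambda_i-\lambda_j|^a$ on the eigenvalues. Splitting off the trace, we obtain
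\begin{equation}\label{eq:weyl}
M_Q(\mu,R)=c\int_{|\lambda|\le R}\ \prod_{i=1}^r\jb{\lambda_i+\mu}^{-\sigma}\prod_{i<j}|\lambda_i-\lambda_j|^a\,d\lambda_2\cdots d\lambda_r,\qquad\sigma:=\frac{as(p-2)}2,
\end{equation}
where $\lambda_1=-\lambda_2-\dots-\lambda_r$. Define
\[
\kappa_0=a(2r-3)+1-2\sigma,\qquad\kappa_1=a(r-1)-\sigma .
\]

\begin{lem}\label{lem:count}
For all sufficiently large $R$ and $\mu$, the following hold.
\begin{enumerate}
\item[(a)] $M_Q(0,2R)-M_Q(0,R)\gtrsim R^{\kappa_0}$.
\item[(b)] $M_Q(0,2R)-M_Q(0,R)\lesssim R^{\kappa_0}$, provided that $\sigma>a(r-3)+1$.
\item[(c)] $M_Q(\mu,r\mu)\gtrsim\mu^{\kappa_1}$.
\end{enumerate}
\end{lem}

\begin{proof}[Proof of Lemma \ref{lem:count}]
(a) Restrict \eqref{eq:weyl} to $\lambda_2\in[4R/5,R]$ and $\lambda_i\in[2i,2i+1]$ for $i\ge3$. Then $\lambda_1=-\lambda_2+O(1)$ and $R<|\lambda|\le2R$. Exactly $2r-3$ of the differences $|\lambda_i-\lambda_j|$ are comparable to $R$, and the others are comparable to $1$. The integrand is thus comparable to $R^{a(2r-3)-2\sigma}$ on a set of measure comparable to $R$.

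(b) By symmetry we may assume $|\lambda_1|\ge\dots\ge|\lambda_r|$. The trace vanishes, so $|\lambda_1|\le(r-1)|\lambda_2|$. Hence $|\lambda_1|\sim|\lambda_2|\sim R$ on the region $R<|\lambda|\le2R$. For $i<j$ we have $|\lambda_i-\lambda_j|\le2\jb{\lambda_i}$. The integrand is therefore at most a constant times
\[
R^{a(2r-3)-2\sigma}\prod_{i=3}^r\jb{\lambda_i}^{a(r-i)-\sigma}.
\]
By the assumption on $\sigma$, the integrals in $\lambda_3,\dots,\lambda_r$ converge. The integral in $\lambda_2$ contributes $O(R)$.

(c) Restrict \eqref{eq:weyl} to $\lambda_i+\mu\in[2i,2i+1]$ for $2\le i\le r$, which is a set of measure $1$. There $\lambda_1=(r-1)\mu+O(1)$ and $|\lambda|^2=r(r-1)\mu^2+O(\mu)\le r^2\mu^2$. The $r-1$ differences involving $\lambda_1$ are comparable to $\mu$, and the others are comparable to $1$. The integrand is comparable to $\mu^{a(r-1)-\sigma}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
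The number $(p-2)/2$ is positive and is not an integer. Doubling it repeatedly, we find $s\ge1$ such that the fractional part $\vartheta$ of $s(p-2)/2$ lies in $[1/2,1)$. Define $r\ge2$ by
\[
\frac{s(p-2)}2=r-2+\vartheta,
\]
and let $Q=Q_{r,s}$ with $\K=\HH$. Then $a=4$, $l\ge5$, and
\begin{equation}\label{eq:kappas}
\sigma=4(r-2+\vartheta)>4(r-3)+1,\qquad\kappa_0=5-8\vartheta,\qquad\kappa_1=4-4\vartheta .
\end{equation}
In particular,
\[
\kappa:=\max(\kappa_0,0)<\kappa_1\le2 .
\]

The order of flatness $2m$ in Proposition \ref{prop:lift} is an even integer, so we first widen the gap between $\kappa$ and $\kappa_1$. Choose an integer $k$ with $k(\kappa_1-\kappa)>2$. Let
\[
P(\xi^{(1)},\dots,\xi^{(k)})=\big(Q(\xi^{(1)}),\dots,Q(\xi^{(k)})\big),
\]
a quadratic map with values in $\R^{kl}$. The integrand of $M_P$ is a product of $k$ integrands of $M_Q$, so
\[
M_P(\mu,R)\le M_Q(\mu,R)^k\le M_P(\mu,\sqrt k\,R).
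\]
Lemma \ref{lem:count} then gives, for every $\varepsilon>0$ and all large $\mu$,
\begin{equation}\label{eq:growth}
M_P(0,R)\lesssim_\varepsilon R^{k\kappa+\varepsilon},\qquad M_P(\mu,\sqrt k\,r\mu)\gtrsim\mu^{k\kappa_1}.
\end{equation}

The interval $(k\kappa,k\kappa_1)$ has length greater than $2$. Hence there is an integer $m$ such that $\beta=klp-2m$ satisfies
\begin{equation}\label{eq:window}
k\kappa<\beta<k\kappa_1 .
\end{equation}
Since $0<\beta<2k$ and $l\ge5$, we have $m\ge1$ and
\begin{equation}\label{eq:admissible}
0<\beta<klp/2-1 .
\end{equation}
So Proposition \ref{prop:lift} applies to $P$ and to $\phi(\xi,z)=|z-P(\xi)|^{2m}$. By \eqref{eq:growth} and \eqref{eq:window}, part (a) shows that \Cp{} holds and that $E^\phi\psi\in L^p$ for all $\psi\in C_c^\infty$. Part (b) shows that \Rp{} fails.

Finally, keep $r,s,k,m$ fixed and let $p$ vary. The quantities $\sigma,\kappa,\kappa_1,\beta$ are continuous in $p$, and the inequalities in \eqref{eq:kappas}, \eqref{eq:window} and \eqref{eq:admissible} are strict. The same conclusions thus hold for all nearby exponents, which gives $p_c(\phi)<p<p_e(\phi)$.
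\end{proof}

\begin{rem}
If $p>2$ is not an integer, there is also a quadratic manifold with $p_c<p<p_e$. In this case $(p-2)/2$ is irrational or has denominator at least $3$, so $s$ can be chosen with $\vartheta>5/8$. Then $\kappa_0<0<\kappa_1$ in \eqref{eq:kappas}, and Proposition \ref{prop:test} applies to $Q_{r,s}$ directly.
\end{rem}

\section{Proof of Theorem \ref{thm:sharp}}

Let $Q=Q_{r,1}$, so that $\sigma=a(p-2)/2$.

\subsection{Bounded densities}
By monotonicity in $p$, it suffices to consider $2\le p<\infty$. The inequality $\kappa_0<0$ is equivalent to $p>2r-1+1/a$, and it implies $\sigma>a(r-3)+1$. Proposition \ref{prop:test} and Lemma \ref{lem:count}(a),(b) therefore show that \Cp{} holds exactly in this range.

In particular \Cp{} holds at $p=2r$. By Subsection \ref{sub:even}, \Rp{} holds for $p\ge2r$. If $p<2r$, then $\kappa_1>0$, and \Rp{} fails by Proposition \ref{prop:test} and Lemma \ref{lem:count}(c). This proves part (a).

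\subsection{Reduction of part (b) to an endpoint}
From now on $\K=\C$, so $d=2r$ and $l=r^2-1$. The condition $p\ge2r$ is necessary by part (a). If $f$ is the indicator function of the ball of radius $\delta$ about the origin, then $|E^Qf|\gtrsim\delta^d$ for $|x|\le c/\delta$ and $|t|\le c/\delta^2$. Letting $\delta\to0$ gives $(d+2l)/(dp)+1/q\le1$, which is the second condition.

For sufficiency, it is enough to prove
\begin{equation}\label{eq:endpoint}
\|E^Qf\|_{2r}\lesssim\|f\|_{2b},\qquad\frac1b=1-\frac{r-1}{r^2}.
\end{equation}
Indeed, $(p,q)=(2r,2b)$ gives equality in both conditions. The rest of the range follows by interpolation with the $L^1\to L^\infty$ bound and H\"older's inequality.

We will bound the left side of \eqref{eq:endpoint} by a norm of the complex Radon transform
\[
\mathcal RF(u,v)=\int_{\C^{r-1}}F(z,u\cdot z+v)\,dz,\qquad(u,v)\in U:=\{u\in\C^{r-1}:\max_i|u_i|\le1\}\times\C ,
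\]
where $u\cdot z=\sum_iu_iz_i$. The change of variables that produces $\mathcal R$ is of the kind used by Drury \cite{Drury84} for $k$-plane transforms. The next lemma is a complex version of an estimate of Oberlin and Stein \cite{OS}; we include the short proof.

\begin{lem}\label{lem:radon}
We have $\|\mathcal RF\|_{L^r(U)}\lesssim\|F\|_{L^b(\C^r)}$.
\end{lem}

\begin{proof}[Proof of Lemma \ref{lem:radon}]
By Fubini's theorem, $\mathcal R$ is bounded from $L^1$ to $L^1(U)$.

Fix a Schwartz function $\varphi$ on $\C$ with $\widehat\varphi=1$ near the origin. Let $F_\delta$ be the convolution of $F$, in its last variable, with $\delta^{-2}\varphi(\cdot/\delta)$. Then $\|\mathcal RF_\delta\|_\infty\lesssim\delta^{-2}\|F\|_1$.

Let $\widetilde F$ be the Fourier transform of $F$ in its last variable. The Fourier transform of $\mathcal RF(u,\cdot)$ at $\omega\in\C$ is
\[
\int_{\C^{r-1}}\widetilde F(z,\omega)\,e\big(\re(\bar\omega\,u\cdot z)\big)\,dz .
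\]
By Plancherel's theorem, its $L^2$ norm in $u\in\C^{r-1}$ is $|\omega|^{-(r-1)}\|\widetilde F(\cdot,\omega)\|_2$. Hence $\|\mathcal R(F-F_\delta)\|_2\lesssim\delta^{r-1}\|F\|_2$.

For sets $A\subset\C^r$ and $B\subset U$ of finite positive measure, we choose $\delta^{r+1}=(|A||B|)^{1/2}$ and find
\[
\int_B\mathcal R\one_A\lesssim\delta^{-2}|A||B|+\delta^{r-1}(|A||B|)^{1/2}\lesssim(|A||B|)^{\frac r{r+1}} .
\]
So $\mathcal R$ is of restricted weak type $(\frac{r+1}r,r+1)$. With $\theta=1-r^{-2}$, we have
\[
\Big(\frac1b,\frac1r\Big)=(1-\theta)(1,1)+\theta\Big(\frac r{r+1},\frac1{r+1}\Big).
\]
Since $b\le r$, the Marcinkiewicz interpolation theorem \cite[Chapter V]{SW} gives the lemma.
\end{proof}

\subsection{The density of the $r$-fold convolution}
For $\boldsymbol\xi=(\xi_1,\dots,\xi_r)\in(\C^r)^r$, put
\[
T(\boldsymbol\xi)=\sum_{j=1}^r\big(\xi_j,Q(\xi_j)\big).
\]
Let $\Xi$ be the $r\times(r-1)$ matrix with columns $\xi_j-\xi_r$, $j<r$.

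\begin{lem}\label{lem:density}
The pushforward of Lebesgue measure under $T$ has a density $\varrho$, and there is $c>0$ such that $\varrho(T(\boldsymbol\xi))=c/\det(\Xi^*\Xi)$ for almost every $\boldsymbol\xi$.
\end{lem}

\begin{proof}[Proof of Lemma \ref{lem:density}]
Let $O$ be a real $r\times(r-1)$ matrix whose columns form an orthonormal basis of $(1,\dots,1)^\perp$. Change variables linearly to $y=\sum_j\xi_j$ and $\eta=(\xi_1,\dots,\xi_r)O\in\C^{r\times(r-1)}$. Then $\sum_j\xi_j\xi_j^*=r^{-1}yy^*+\eta\eta^*$, and so
\[
T=\big(y,\ r^{-1}Q(y)+Q_{r,r-1}(\eta)\big).
\]
Also, $\eta$ is $\Xi$ times a fixed invertible matrix. It therefore suffices to show that the pushforward of $d\eta$ under $Q_{r,r-1}$ has a density whose value at $Q_{r,r-1}(\eta)$ is $c/\det(\eta^*\eta)$.

This pushforward and Lebesgue measure on $V$ are both invariant under unitary conjugation, so we may compare their eigenvalue distributions. For $t\in V$ with eigenvalues $\lambda_1\ge\dots\ge\lambda_r$, use the linear coordinates $\nu_i=\lambda_i-\lambda_r$, $i<r$. By Weyl's formula, Lebesgue measure on $V$ induces the density
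\[
c\prod_{i<r}\nu_i^2\prod_{i<j<r}(\nu_i-\nu_j)^2 .
\]
If $t=Q_{r,r-1}(\eta)$, then the $\nu_i$ are the eigenvalues of $\eta^*\eta$, because the smallest eigenvalue of $\eta\eta^*$ is zero. By the Wishart formula for complex $r\times(r-1)$ matrices \cite[Section 4.1]{AGZ}, the measure $d\eta$ induces on them the density
\[
c\prod_{i<r}\nu_i\prod_{i<j<r}(\nu_i-\nu_j)^2 .
\]
The quotient is a constant multiple of $\prod_i\nu_i^{-1}=1/\det(\eta^*\eta)$.
\end{proof}

\subsection{Proof of the endpoint estimate}
Let $f$ be bounded and compactly supported, and put $F=|f|^2$. The function $(E^Qf)^r$ is the inverse Fourier transform of the pushforward of $\prod_jf(\xi_j)\,d\boldsymbol\xi$ under $T$. For a test function $H$, the Cauchy--Schwarz inequality gives
\[
\Big|\int\prod_jf(\xi_j)\,H(T\boldsymbol\xi)\,d\boldsymbol\xi\Big|^2\le\int\prod_jF(\xi_j)\,\varrho(T\boldsymbol\xi)\,d\boldsymbol\xi\cdot\int\frac{|H(T\boldsymbol\xi)|^2}{\varrho(T\boldsymbol\xi)}\,d\boldsymbol\xi ,
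\]
and the last integral equals $\|H\|_2^2$. By duality, Plancherel's theorem and Lemma \ref{lem:density},
\begin{equation}\label{eq:cs}
\|E^Qf\|_{2r}^{2r}\lesssim\int\frac{\prod_jF(\xi_j)}{\det(\Xi^*\Xi)}\,d\boldsymbol\xi .
\end{equation}

Let $\Delta_i$ be the minor of $\Xi$ obtained by deleting row $i$. By the Cauchy--Binet formula, $\det(\Xi^*\Xi)=\sum_i|\Delta_i|^2$. Split the integral in \eqref{eq:cs} according to which $|\Delta_i|$ is largest. Permuting the coordinates of $\C^r$ preserves $\|F\|_b$, so it suffices to treat the region where $|\Delta_r|$ is largest and nonzero.

Write $\xi_j=(z_j,w_j)\in\C^{r-1}\times\C$; then $\Delta_r$ depends only on the $z_j$. There is a unique pair $(u,v)$ with $w_j=u\cdot z_j+v$ for all $j$. By Cramer's rule $|u_i|=|\Delta_i/\Delta_r|\le1$, so $(u,v)\in U$. For fixed $z_1,\dots,z_r$, the map $(u,v)\mapsto(w_1,\dots,w_r)$ has real Jacobian $|\Delta_r|^2\le\det(\Xi^*\Xi)$. The contribution of this region is therefore at most
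\[
\int_U\int\prod_{j=1}^rF(z_j,u\cdot z_j+v)\,dz_1\cdots dz_r\,du\,dv=\|\mathcal RF\|_{L^r(U)}^r .
\]
By Lemma \ref{lem:radon}, this is $\lesssim\|F\|_b^r=\|f\|_{2b}^{2r}$. This proves \eqref{eq:endpoint} and completes the proof of Theorem \ref{thm:sharp}.\qed

\end{document}
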